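\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.75,top=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\yes}{\textsc{yes}}
\newcommand{\no}{\textsc{no}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cng}{cong}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Maintaining Constant-Approximate Multi-Commodity Flows\\ in Fully Dynamic Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Fast algorithms for multi-commodity flow in a changing graph have so far been of two kinds:
\begin{enumerate}
\item[a)] those that maintain routing paths, but need the graph to be an expander or a router, and
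\item[b)] those that work on every graph, but estimate the congestion through cuts, and so lose at least the logarithmic flow-cut gap.
\end{enumerate}
This paper removes both limitations. For every constant $\epsilon>0$, we give a deterministic data structure for an arbitrary undirected uncapacitated graph under insertions and deletions of edges and of unit demand pairs. After each update, it either correctly reports that the demand does not fit into the graph, or holds a routing of \emph{constant} congestion from which routes can be sampled. The work per update is $\bigO(n^\epsilon)$ in the \emph{worst case}. With a factor $h$ more work, it also respects a bound $h$ on the length of the routes up to a constant.

The key is a decomposition into clusters that route between their boundary edges with constant congestion. It also shows that a graph whose terminals have total degree $k$ has a flow sparsifier of quality $\bigO(1/\delta^2)$ with $k^{1+\delta}$ edges, computable in polynomial time. The previous size bound for constant quality was $k^{\bigO(\log\log k)}$ (Chuzhoy, STOC 2012).
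\end{abstract}

\section{Introduction}

We give a deterministic data structure that keeps a multi-commodity demand routed with constant congestion in an arbitrary undirected graph, while edges and demand pairs come and go, with $n^\epsilon$ worst-case work per update.

In the \textit{multi-commodity flow} problem, each of many vertex pairs wants to send one unit of flow, and the goal is to minimize the \textit{congestion}, the largest amount of flow on an edge. On a static graph, a constant approximation can be computed in time $n^{1+\epsilon}$, where $n$ is the size of the input \cite{HHLRS24}.

Much less is known when the graph changes. Haeupler and Roeyskoe \cite{HR25} maintain a routing under edge deletions by embedding a \textit{self-pruning} router into the graph. For this the graph must be a good router to begin with, some vertices are given up with every deletion, and the congestion grows by a small polynomial factor. They point out that for general dynamic graphs, no structure with sublinear update time was known to give access to short routes of low congestion. This leaves the following question.

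\begin{quote}
\textit{Can a low-congestion routing be maintained efficiently on an arbitrary graph, under both insertions and deletions, without giving up any vertices?}
\end{quote}

If only the \textit{value} of the optimal congestion is wanted, the dynamic expander hierarchy \cite{GRST21} approximates it within $n^{o(1)}$ on every uncapacitated graph. That structure and its relatives certify congestion by cuts. Cuts can underestimate the congestion by a factor $\Theta(\log n)$ \cite{LR99}, so no tuning of such a structure reaches the static guarantee.

\begin{quote}
\textit{Can a dynamic algorithm beat the flow-cut gap, and lose only a constant factor in congestion?}
\end{quote}

We answer both questions positively.

\section{Our Results}

An \textit{instance} $(G,D)$ consists of an undirected multigraph $G=(V,E)$ and a multiset $D$ of vertex pairs, called \textit{requests}. We write $\cng(G,D)$ for the least congestion of a fractional flow that sends one unit for each request. An \textit{update} inserts or deletes one edge or one request. Throughout, $n$ is an upper bound on $|V|+|E|+|D|$.

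\begin{theorem}\label{thm:main}
For every constant $\epsilon>0$, there is a constant $C_\epsilon=2^{\poly(1/\epsilon)}$ and a deterministic data structure that maintains an instance $(G,D)$ under updates, and after each update gives one of two verdicts:
\begin{itemize}
\item \no. In this case $\cng(G,D)>1$.
\item \yes. In this case the structure holds a routing of $D$ in $G$ of congestion at most $C_\epsilon$. Given a request, it can sample a walk $W$ from the flow of that request in expected time $\bigO(n^\epsilon)\cdot(1+\mathbb{E}|W|)$.
\end{itemize}
Initialization takes $\bigO(n^{1+\epsilon})$ work, and each update takes $\bigO(n^\epsilon)$ work in the worst case.
\end{theorem}

Sampling one walk per request and erasing its cycles gives an integral routing of congestion $\bigO(\log n/\log\log n)$ with high probability, by a Chernoff bound. To test against congestion $\kappa$ instead of $1$, replace each edge by $\kappa$ parallel copies. If only the value is wanted, sampling avoids the resulting dependence on $\kappa$.

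\begin{corollary}\label{cor:value}
For every constant $\epsilon>0$, there is a randomized data structure with $\bigO(n^\epsilon)$ worst-case work per update that maintains a $2^{\poly(1/\epsilon)}$-approximation of $\max(1,\cng(G,D))$. Each answer is correct with high probability against an oblivious adversary.
\end{corollary}

The update time in Theorem~\ref{thm:main} does not depend on how long the routes are, and the theorem does not bound their length. A simpler form of the algorithm does.

\begin{theorem}\label{thm:short}
For every constant $\epsilon>0$ and every integer $1\le h\le n$, there is a deterministic data structure that after each update either
\begin{itemize}
\item correctly reports that $D$ has no routing of congestion $1$ over paths of at most $h$ edges, or
\item holds a routing of $D$ of congestion at most $C_\epsilon$, in which each request is split over $\bigO(\log n)$ explicitly stored paths of at most $C_\epsilon h$ edges.
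\end{itemize}
Initialization takes $\bigO(hn^{1+\epsilon})$ work, and each update takes $\bigO(hn^\epsilon)$ work in the worst case.
\end{theorem}

Theorem~\ref{thm:main} rests on a new static result. A graph $H$ is a \textit{flow sparsifier of quality $q$} for a graph $G$ with terminals $T$ if it contains $T$, and every real-valued demand on $T$ has optimal congestion in $G$ between $1$ and $q$ times its optimal congestion in $H$.

\begin{theorem}\label{thm:sparsifier}
Let $G$ be an uncapacitated multigraph whose terminals have total degree $k$, and let $\delta\in(0,1]$. In polynomial time, one can contract disjoint sets of non-terminals of $G$ to obtain a flow sparsifier of quality $\bigO(1/\delta^2)$ with at most $k^{1+\delta}$ edges.
\end{theorem}

We note two restrictions. Capacities and demands change by one unit per update, so an edge of capacity $c$ costs $c$ updates. Also, unlike \cite{HR25}, we do not bound how many routes change in a single update.

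\section{Related Work}

\textbf{Routing in Dynamic Expanders.} Besides \cite{HR25}, Chuzhoy and Parter \cite{CP25} maintain a pruned router under edge deletions. Haeupler and Paramonov \cite{HP26} maintain paths of polylogarithmic length and congestion with polylogarithmic amortized work, in a decremental graph that is promised to stay an expander. Our pruning step uses the trimming procedure of Saranurak and Wang \cite{SW19}, which builds on the local flows of \cite{HRW17}.

\textbf{Flows in General Dynamic Graphs.} The closest earlier result is the expander hierarchy of Goranci, R\"acke, Saranurak and Tan \cite{GRST21}. It has $n^{o(1)}$ update time and estimates the congestion of any queried demand within $n^{o(1)}$. We follow its plan of repeatedly contracting clusters that are well linked to their boundary. Dynamic $j$-trees give polylogarithmic approximations to cut problems with polynomial update time \cite{CGHPS20,GHKMZ26}. To our knowledge, no earlier algorithm with sublinear update time approximates multi-commodity flow in general graphs within $o(\log n)$.

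\textbf{Flow Sparsifiers.} Flow sparsifiers were introduced by Leighton and Moitra \cite{LM10}, who showed that constant quality is impossible without non-terminal vertices. Chuzhoy \cite{Chu12} obtained constant quality with size $k^{\bigO(\log\log k)}$, in time exponential in $k$. For the weaker task of preserving cuts she obtained size $\bigO(k^3)$. Splitting a cluster until it is well linked goes back to R\"acke \cite{Rac02}, and accepting a polynomial growth of the boundary in return for constant linkedness is the idea of Chuzhoy's cut sparsifier. Our contribution is a way to make that trade for flows. It uses region growing \cite{LR99} at doubly exponential size scales. This is in the spirit of Seymour \cite{Sey95} and of the flow-expander decomposition of Bansal, Jambulapati and Saranurak \cite{BJS26}, both of which avoid paying a full logarithm at every level of a recursion.

\textbf{Other Tools.} We compute flows by multiplicative weights \cite{GK07} on top of the distance oracle of Haeupler, Long and Saranurak \cite{HLS24}. The reduction from worst-case updates to a few batches is from \cite{NSW17,JS21}. Sending pruned material directly to the top of a hierarchy, so that it does not multiply from level to level, follows Meierhans and Probst Gutenberg \cite{MP25}.

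\section{Preliminaries}

\textbf{Graphs.} Graphs are undirected and uncapacitated, and may have loops and parallel edges. We write $\partial Z$ for the set of edges leaving a vertex set $Z$, and $E(v,Z)$ for the edges between $v$ and $Z$. For edge lengths $\ell\ge0$, the total length is $\ell(E)$. The distance is $\dist_\ell$, and the distance over paths of at most $h$ edges is $\dist^h_\ell$. For a request $i$, $\dist_\ell(i)$ is the distance between its ends.

\textbf{Demands and Routings.} A \textit{demand} gives a nonnegative value to each vertex pair. It \textit{respects} a vertex weighting $a$ if the total value of the pair ends at each vertex $v$ is at most $a(v)$. A \textit{routing} gives each pair a distribution over walks between its ends. Its congestion is the largest expected number of traversals of an edge, with each pair weighted by its value. Requests have value $1$.

\textbf{Deficiency.} Consider flows of congestion at most $1$ that send at most one unit for each request. The \textit{deficiency} $\dfc(G,D)$ is $|D|$ minus the largest total value of such a flow. We define $\dfc^h$ in the same way with paths of at most $h$ edges. We use the following facts.
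\begin{itemize}
\item $\dfc(G,D)>0$ if and only if $\cng(G,D)>1$.
\item One update lowers $\dfc$ or $\dfc^h$ by at most $1$, as an edge or a request accounts for at most one unit of flow.
\item Identifying vertices, dropping loops and dropping requests do not increase the deficiency.
\end{itemize}
If request $i$ sends $f_i\le 1$ units, then $\min(1,\dist^h_\ell(i))$ is at most $1-f_i$ plus the $\ell$-cost of its flow. Summing gives
\begin{equation}\label{eq:dual}
\dfc^h(G,D)\ \ge\ \sum_{i\in D}\min\bigl(1,\dist^h_\ell(i)\bigr)-\ell(E)
\end{equation}
for all lengths $\ell$, and likewise without $h$.

\textbf{Norms.} We fix $\delta\in(0,1]$ and write $\|\cdot\|$ for the $(1+\delta)$-norm. Suppose a nonnegative vector $y$ has sum at most $k$ and entries at most $\theta k$, where $\theta\le1$. Then $\|y\|^{1+\delta}\le k(\theta k)^\delta$, so
\begin{equation}\label{eq:norm}
\|y\|\ \le\ \theta^{\delta/2}k\ \le\ k-\tfrac{\delta}{2}(1-\theta)k .
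\end{equation}

\textbf{Distance Oracles.} The only black box in the proofs of Theorems~\ref{thm:main} and~\ref{thm:short} is the following.

\begin{theorem}[\cite{HLS24}]\label{thm:oracle}
For every constant $\delta>0$ there is an integer $\alpha=2^{\poly(1/\delta)}$ and a deterministic data structure for undirected graphs with $N$ vertices, $m$ edges and integer lengths in $[1,\poly(N)]$, with $\bigO((m+N)N^\delta)$ initialization time. In $\bigO(N^\delta)$ worst-case time, it inserts or deletes an edge, or returns for given $u,v$ an estimate between $\dist(u,v)$ and $\alpha\dist(u,v)$. It can also report a $(u,v)$-walk no longer than the estimate, in $\bigO(N^\delta)$ time per edge.
\end{theorem}

\section{Constant-Congestion Clusters and Algorithm Overview}\label{sec:static}

Call the ends inside a vertex set $X$ of the edges of $\partial X$ the \textit{ports} of $X$. Suppose $G[X]$ can route, with constant congestion, every demand that puts at most one unit on each port. Then contracting $X$ changes the congestion of flows by only a constant factor. If $X$ cannot do this, we would like to split it. A sparse cut need not exist, but linear programming duality does give a metric in which the ports are far apart.

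Cutting that metric into parts of low diameter can increase the number of ports by a logarithmic factor. We show that this loss is confined to parts with few ports, so that it disappears in the $(1+\delta)$-norm. In this section, all hidden constants are absolute.

\subsection{Low-Diameter Partitions without a Logarithmic Loss}

\begin{lemma}\label{lem:ldd}
There is an absolute constant $C_1$ such that the following holds. Given a graph with lengths $\ell\ge0$ and a number $t>0$, one can partition the vertices, deterministically and in near-linear time, so that any two vertices of the same part have $\dist_\ell<t$, and the parts $Z$ satisfy
\[
\bigl\|(|\partial Z|)_Z\bigr\|\ \le\ \frac{C_1\,\ell(E)}{\delta t}.
\]
\end{lemma}

\begin{proof}
Scale so that $t=1$. If $\ell(E)=0$, take the connected components. Otherwise let
\[
s_j=2^{\lceil1/\delta\rceil 2^j},\qquad w_j=2^{-j}/4,
\]
and let $J\ge0$ be minimal with $s_J\ge|V|$. We start with all parts singletons and run rounds $j=J,\dots,0$. Parts keep their names as they grow or shrink, and may become empty. At the start of round $j$, at most $s_j$ parts are \textit{heavy}. Initially all are.

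\textit{One round.} Go through the heavy parts in any order. For the current part $Z$, work in the graph induced on the vertices not yet taken in this round. Take a ball of radius $r\le w_j$ around the untaken vertices of $Z$, if there are any, and make this ball the new $Z$. Parts that are not heavy lose the vertices that are taken.

The radius is chosen by region growing. Let $\vol(r)$ be $\ell(E)/s_j$ plus the total length of the portions of edges within distance $r$ of the starting set. The derivative of $\vol$ is at least the number of edges leaving the ball, and $\vol(w_j)/\vol(0)\le s_j+1$. So for some $r\le w_j$, at most $\vol(r)\ln(s_j+1)/w_j$ edges leave the ball. Dijkstra's algorithm finds such a ball while scanning only the edges incident to it.

The volumes of the balls of one round sum to at most $2\ell(E)$. After the round, let $x_j(Z)$ be the number of edges of $\partial Z$ with an end in some ball. Each such edge was cut when the first of its ends was taken, so
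\[
\sum_Z x_j(Z)\ \le\ \frac{4\ell(E)\ln(s_j+1)}{w_j}\ =\ \bigO\bigl(4^j\ell(E)/\delta\bigr).
\]
If $j\ge1$, the $s_{j-1}$ parts with the largest values of $x_j$ are the heavy parts of the next round. Let $y_j$ be $x_j$ with the entries of these parts set to zero. After round $0$ no part is heavy, and we let $y_0=x_0$.

\textit{Analysis.} Round $j$ increases the largest distance within a part by at most $2w_j$, and these increases sum to less than $1$.

We claim that after round $j$, every part that is not heavy has $|\partial Z|\le\sum_{i\ge j}y_i(Z)$. If $Z$ was heavy during round $j$, it is now a ball and $|\partial Z|=x_j(Z)=y_j(Z)$. Otherwise $Z$ only lost vertices to balls, so its boundary grew by at most $x_j(Z)=y_j(Z)$, and the claim follows by induction.

For $j\ge1$, each entry of $y_j$ is at most a $1/s_{j-1}$ fraction of the sum of $x_j$. We have $s_{j-1}^{-\delta/2}\le2^{-2^{j-2}}$. By the claim and \eqref{eq:norm},
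\[
\bigl\|(|\partial Z|)_Z\bigr\|\le\sum_j\|y_j\|\le\bigO\bigl(\ell(E)/\delta\bigr)\Bigl(1+\sum_{j\ge1}4^j\,2^{-2^{j-2}}\Bigr)=\bigO\bigl(\ell(E)/\delta\bigr).\qedhere
\]
\end{proof}

\subsection{Flow Sparsifiers of Almost Linear Size}

\begin{proof}[Proof of Theorem~\ref{thm:sparsifier}]
Let $\kappa=\max(8C_1,16)/\delta^2$. We refine a partition of the non-terminals into clusters, starting from a single cluster. The potential $\sum_X|\partial X|^{1+\delta}$ starts at no more than $k^{1+\delta}$ and will never increase. Splitting a cluster into its connected components does not increase it, so we keep all clusters connected.

Consider a cluster $X$ with $b\ge2$ ports. Test by linear programming whether $G[X]$ can route $1/b$ units for every ordered pair of ports with congestion $\kappa$. If it can, then it routes every demand with at most one unit per port with congestion $\kappa$, by sending each pair through a uniformly random port.

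If it cannot, duality gives lengths $\ell$ on $G[X]$ of total length less than $b\Delta/\kappa$, where $\Delta$ is the expected distance between two independent random ports. Apply Lemma~\ref{lem:ldd} to $G[X]$ with $t=\Delta/2$. As in \cite{LR99}, there are two cases.
\begin{itemize}
\item \textit{Every part has at most $b/2$ of the ports of $X$.} Split $X$ into these parts. By \eqref{eq:norm} and the triangle inequality, their boundary sizes in $G$ have norm at most $b-\delta b/4+2C_1b/(\delta\kappa)\le b$.
\item \textit{Some part $Z$ has more than $b/2$ of them.} Let $f(v)=\dist_\ell(v,Z)$. Since $\dist_\ell(u,v)\le f(u)+f(v)+\Delta/2$, the sum of $f$ over the ports is at least $b\Delta/4$. The sum of $|f(u)-f(v)|$ over the edges of $G[X]$ is less than $b\Delta/\kappa$. Integrating over $\theta\ge0$, some set $S=\{v:f(v)>\theta\}$ has $w\ge1$ ports and at most $4w/\kappa$ edges to $X\setminus S$. It avoids $Z$, so $w<b/2$. Split $X$ into $S$ and $X\setminus S$. By \eqref{eq:norm}, the two boundary sizes have norm at most $b-\delta w/2+8w/\kappa\le b$.
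\end{itemize}
After fewer than $|V|$ splits, all clusters pass the test. Contract them and drop the loops and the isolated non-terminals to obtain $H$. It has at most $(k+\sum_X|\partial X|)/2\le k^{1+\delta}$ edges. Contraction does not increase congestion. Conversely, a routing of congestion $q$ in $H$ puts at most $q$ units on each port, so it can be completed inside the clusters with congestion $\kappa q$.
\end{proof}

\subsection{Overview of the Dynamic Algorithm}

From here on, $\delta$ is a sufficiently small constant multiple of $\epsilon$, $n$ is large in terms of $\delta$, and
\[
B=\lceil n^{3\delta}\rceil .
\]
The notation $\bigO(\cdot)$ now hides factors that depend on $\delta$, and $\tilde\bigO(\cdot)$ also hides powers of $\log n$. The constant in an exponent $n^{\bigO(\delta)}$ is always absolute.

We shrink an instance in two steps. First we route all but about a $1/B$ fraction of the requests with constant congestion. If this fails, the deficiency is so large that the verdict stays \no{} for many updates. Then we contract clusters as above, treating the ends of the remaining requests as ports. This makes the instance polynomially smaller, so a constant number of repetitions suffice.

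To prepare for updates, a cluster must also be able to route $1/B$ units from each end of each of its own edges. It can then repair $r$ changes by giving up a set of volume $\bigO(Br)$ (Section~\ref{sec:prune}). This is more than the factor by which a level shrinks the instance, so it must not be multiplied over the levels. Fortunately, the set given up is attached to the rest by only $\bigO(r)$ ports. Its vertices stay uncontracted on all existing higher levels, and only those few ports cause further repairs.

Each repair loses a constant factor in congestion. We therefore let the structure process only a constant number of batches, which is enough for worst-case bounds (Section~\ref{sec:dynamic}).

\section{Pruning a Router with Constant Loss}\label{sec:prune}

A \textit{weighted graph} $(Y,a)$ is a graph with polynomially bounded integer vertex weights $a(v)\ge\max(1,\deg_Y(v))$.

\begin{definition}[Schemes and Routers]
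A \textit{scheme} on $(Y,a)$ is a randomized procedure that on input $(u,v)$ returns either a $(u,v)$-walk or a \textit{broken walk}. The latter consists of a walk from $u$ to some $u'$ and a walk from some $v'$ to $v$, and $u',v'$ are its \textit{loose ends}. The scheme has \textit{congestion} $c$ and \textit{defect} $x$ if, on every demand that respects $a$,
\begin{itemize}
\item each edge is traversed at most $c$ times in expectation, and
\item each vertex $v$ has at most $x(v)$ loose ends in expectation.
\end{itemize}
Its \textit{cost} is the largest expected running time over all inputs. A \textit{router} is a scheme of defect zero.
\end{definition}

Suppose edges are deleted from a router of congestion $c$. Breaking each walk at its first and last deleted edge leaves a scheme whose defect at $v$ is $c$ times the number of deleted edge ends at $v$. The next lemma turns any scheme back into a router. We write $|x|=\sum_vx(v)$.

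\begin{lemma}[Pruning]\label{lem:prune}
Let $(Y,a)$ have a scheme of integer congestion $c\ge1$, integer defect $x$ and cost $\tau$. In deterministic time $\tilde\bigO(c^2|x|)$, one can find a vertex set $P$ with
\[
a(P)\le8|x|\qquad\text{and}\qquad|\partial P|\le|x|/c,
\]
and a router on $(Y-P,\,a+z)$ of congestion $7c$ and cost $\tilde\bigO(\tau+c)$, where $z(v)=x(v)+c\,|E(v,P)|$.
\end{lemma}

We use the following form of trimming \cite{SW19}, proven in Appendix~\ref{app:flow} for completeness.

\begin{lemma}\label{lem:flow}
Given access to a weighted graph $(Y,a)$, an integer $u\ge1$ and an integer vector $s\ge0$, one can find in deterministic time $\tilde\bigO(u^2|s|)$ a vertex set $P$ and a multiset of paths in $Y-P$ such that
\begin{itemize}
\item $a(P)\le2|s|$ and $u|\partial P|\le|s|$,
\item exactly $s(v)+u|E(v,P)|$ paths start at each $v\notin P$, and at most $a(v)$ end there, and
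\item each edge lies on at most $u$ paths.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:prune}]
Apply Lemma~\ref{lem:flow} with $s=4x$ and $u=4c$. This gives the bounds on $P$, and $4z(v)$ paths from each remaining vertex $v$.

An \textit{escape} from $v$ follows a uniformly random one of these paths. If the path has more than $4c$ edges, the escape stops after a uniformly random number of edges in $\{1,\dots,4c\}$. Suppose each $v$ starts $z(v)$ units of escapes, so that each path carries $1/4$ unit. Then each edge carries at most $c$ units. At most $4c\deg(w)$ paths enter a vertex $w$, so the amount that stops at $w$ is at most $(a(w)+\deg(w))/4\le a(w)/2$.

The new router builds a walk from both ends. First, each end $v$ takes an escape with probability $z(v)/(a(v)+z(v))$. Then it repeats the following round:
\begin{enumerate}
\item Run the old scheme on the two current ends. If it returns an unbroken walk that avoids $P$, use this walk and stop.
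\item Otherwise, follow the output inward from each side, until it breaks or is about to enter $P$. Take an escape from each of the two vertices reached.
\end{enumerate}
Consider a demand that respects $a+z$. The initial escapes cause congestion at most $c$ and leave a demand that respects $\frac32a$. Suppose the demand entering a round respects $\theta a$. The old scheme causes congestion at most $\theta c$. In step 2, at most $\theta x(v)$ units halt at $v$ because of a break, and at most $\theta c$ units because of each edge from $v$ to $P$. So at most $\theta z(v)$ units escape from $v$. These cause congestion at most $\theta c$, and the demand entering the next round respects $\theta a/2$. The total congestion is at most $c+2c\cdot\frac32\cdot2=7c$.

Applying this to one unit between two distinct vertices shows that round $j$ is reached with probability $\bigO(2^{-j}|a|)$. Hence the procedure ends after $\bigO(\log n)$ rounds in expectation, each of expected time $\tilde\bigO(\tau+c)$.
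\end{proof}

\section{Fast Decomposition into Routers}

The proof of Theorem~\ref{thm:sparsifier} solves linear programs and may split off very small sets. In this section we obtain such a decomposition in almost linear time, together with the routers.

\subsection{Routing Most Requests}

Let $C_0=8\alpha$, with $\alpha$ from Theorem~\ref{thm:oracle}.

\begin{lemma}\label{lem:mwu}
Let $G$ be a graph with $m=\bigO(n)$ edges, $R$ a nonempty set of requests, and $\lambda,\beta,h$ positive integers with $h=\bigO(n)$. A deterministic algorithm with work $(m+|R|h)\,n^{\bigO(\delta)}$ finds one of the following.
\begin{enumerate}
\item[(a)] A routing of all but at most $4\beta$ requests with congestion at most $4C_0\lambda$. Each routed request uses $\bigO(\log n)$ paths of at most $2\alpha h$ edges, and each edge lies on $\bigO(\lambda\log n)$ paths.
\item[(b)] Lengths $\ell$ with $\lambda\,\ell(E)+\beta/C_0<\sum_{i\in R}\min(1,\dist^h_\ell(i))$.
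\end{enumerate}
If $h\ge2C_0\lambda m/\beta$, then (b) can be replaced by
\begin{enumerate}
\item[(b$'$)] Lengths $\ell$ with $\lambda\,\ell(E)+\beta/(2C_0)<\sum_{i\in R}\min(1,\dist_\ell(i))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each edge capacity $c=C_0\lambda$. Add one more resource, the \textit{bypass}, of capacity $\beta$, which any request may use instead of a path. A resource of capacity $c'$ that has been used $f$ times has \textit{price} $2^{\lfloor f/c'\rfloor}/c'$. Its \textit{potential} is $1$ plus the prices paid for it so far. This is the piecewise linear interpolation of $2^{f/c'}$ at the multiples of $c'$, and so is at least $2^{f/c'}$. Let $\ell$ be the edge prices, $z$ the price of the bypass and $\Phi$ the total potential. Then $\Phi\ge c\,\ell(E)+\beta z$, and initially $\Phi=m+1$.

\textit{Finding paths.} For each power of two $\mu\le\poly(m+h)$, keep an oracle for the integer lengths $hc\,\ell(e)+\mu$. (Subdivide parallel edges, and pad the graph to at least $m+h$ vertices.) For a request $i$ with distinct ends, take the least $\mu$ whose estimate is at most $2\alpha\mu h$, if there is one. Fetch the walk and erase its cycles. The resulting path has at most $2\alpha h$ edges and price at most $2\alpha\mu/c$. Every $\mu\ge c\dist^h_\ell(i)$ passes the test, so the price is at most $4\alpha\dist^h_\ell(i)$. A request with equal ends gets the empty path.

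\textit{Phases.} Run $\rho=\lceil\log_2(m+2)\rceil$ phases. In each phase, every request in turn uses the cheaper of its path and the bypass.

Suppose that $\Phi$ ever exceeds twice its value at the start of the current phase. Then we stop. The prices paid in this phase sum to more than $\Phi/2$, and prices only rise, so
\[
c\,\ell(E)+\beta z\ \le\ \Phi\ <\ 8\alpha\sum_{i\in R}\min\bigl(z,\dist^h_\ell(i)\bigr).
\]
Dividing by $C_0z$ gives (b) for the lengths $\ell/z$.

Otherwise, $\Phi\le4^\rho$ at the end. So each edge was used at most $2\rho c$ times, and the bypass at most $2\rho\beta$ times. At most $4\beta$ requests used the bypass in more than half of the phases. Splitting every other request evenly over its paths gives (a).

There are $\tilde\bigO(|R|h)$ oracle operations and reported edges, which gives the work bound. For (b$'$), add $1/h$ to each length in (b). Paths of more than $h$ edges now have length above $1$, and $\lambda\ell(E)$ grows by $\lambda m/h\le\beta/(2C_0)$.
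\end{proof}

\subsection{The Decomposition}

\begin{lemma}\label{lem:decomp}
Let $(G,a_0)$ be a weighted graph of total weight $k_0=\bigO(n)$. For a vertex set $X$ and $v\in X$, let
\[
a_X(v)=a_0(v)+B\,|E(v,V\setminus X)|,\qquad k(X)=\sum_{v\in X}a_X(v).
\]
With deterministic work $k_0\,n^{\bigO(\delta)}$, one can partition $V$ into clusters $X$ with $\sum_Xk(X)\le4k_0^{1+\delta}$, and build on each $(G[X],a_X)$ a router of congestion $\bigO(B)$ and cost $n^{\bigO(\delta)}$.
\end{lemma}

\begin{proof}
We describe a recursive procedure on a set $X$, starting with $V$. Let $k=k(X)$. If $k\le300$, output the connected components of $G[X]$ and route along spanning trees. Otherwise let
\[
d=\lceil1/\delta\rceil,\qquad b=\lceil k^{1/d}\rceil,\qquad\beta=\lfloor kb/300\rfloor,\qquad\lambda=\kappa Bb,
\]
where $\kappa$ is an integer constant chosen below.

Place $a_X(v)$ \textit{tokens} on each vertex $v$, and number all tokens by $\mathbb{Z}_k$. For every token $p$, position $0\le i<d$ and digit $0\le j<b$, create a request $(p,i,j)$ between the vertices of the tokens $p$ and $p+jb^i$. There are $K=kdb$ requests, and each token accounts for $2K/k$ request ends. Apply Lemma~\ref{lem:mwu} to $G[X]$ with $h=\lceil2C_0\lambda k/\beta\rceil=\bigO(B)$. As $G[X]$ has at most $k$ edges, we get outcome (a) or (b$'$).

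\textbf{Outcome (a).} We use Valiant's random midpoint \cite{Val82} to build a scheme on $(G[X],b\,a_X)$. Given a pair, pick a uniformly random token $y$, and walk to it from each of the two ends as follows. Pick a random token $p$ on the end, and a random integer in $[0,b^d)$ congruent to $y-p$ modulo $k$. Its $d$ digits in base $b$ describe a chain of $d$ requests from $p$ to $y$. Replace each request by a path sampled from its routing. If unrouted requests occur, break the walk at the first and the last of them.

Consider a demand that respects $b\,a_X$. Each token starts at most $b$ units of chains. Each integer is picked with probability at most $1/(k\lfloor b^d/k\rfloor)\le2/b^d$. A request $(p,i,j)$ is used by $b^{d-1}$ integers, each from exactly one starting token, so it carries at most $2$ units. Hence the scheme has congestion $c=8C_0\lambda$. Its defect $x$ is $2$ for each end of an unrouted request, so $|x|\le16\beta$.

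Apply Lemma~\ref{lem:prune}. As $c\ge Bb$, it gives a set $P$ with
\[
a_X(P)\le\frac{8|x|}{b}\le\frac{128k}{300}\qquad\text{and}\qquad B\,|E(P,X\setminus P)|\le\frac{|x|}{b}\le\frac{16k}{300}.
\]
It also gives a router on $G[X\setminus P]$ of congestion $7c$, for weights at least $b\,a_{X\setminus P}$. For the weights $a_{X\setminus P}$, its congestion is $7c/b=\bigO(B)$. We output $X\setminus P$ and recurse on $P$. Note that $k(X\setminus P)\le2k$ and $k(P)\le k/2$.

\textbf{Outcome (b$'$).} Let $\gamma=1/(2400C_0d)$. As $\beta\ge kb/600$, the lengths satisfy $\ell(E)\le K/\lambda$ and $\sum_i\min(1,\dist_\ell(i))>2\gamma K$. So at least $\gamma K$ requests have distance at least $\gamma$. Apply Lemma~\ref{lem:ldd} to $G[X]$ with $t=\gamma$, and recurse on every part.

For any part $Z$, each of these far requests has an end outside $Z$. Hence at least $\gamma k/2$ tokens lie outside $Z$. We have $k(Z)=a_X(Z)+B|E(Z,X\setminus Z)|$, so by \eqref{eq:norm} and Lemma~\ref{lem:ldd},
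\begin{equation}\label{eq:shrink}
\bigl\|(k(Z))_Z\bigr\|\ \le\ k-\frac{\delta\gamma k}{4}+\frac{C_1kd}{\kappa\delta\gamma}\ \le\ \Bigl(1-\frac{\delta\gamma}{8}\Bigr)k,
\end{equation}
where we choose $\kappa=\lceil8C_1d/(\delta\gamma)^2\rceil$.

\textbf{Size and Work.} By induction, the clusters produced from $X$ have total weight at most $4k^{1+\delta}$. In outcome (b$'$) this follows from \eqref{eq:shrink}. In outcome (a) it follows from $2k+4(k/2)^{1+\delta}\le4k^{1+\delta}$.

The weight drops by a constant factor in every recursive call, so the depth is $\bigO(\log n)$. The sets at any one depth satisfy $\sum k(X)\le\sum k(X)^{1+\delta}\le k_0^{1+\delta}$. As $b=\bigO(n^\delta)$, a call on $X$ takes work $k(X)\,n^{\bigO(\delta)}$ outside its recursive calls.
\end{proof}

\section{Dynamic Routing in General Graphs}\label{sec:dynamic}

We first build a structure that starts from the empty instance and processes at most $\zeta=\lceil1/\delta\rceil+1$ batches of updates. It spends $r\,n^{\bigO(\delta)}$ work on a batch of $r$ updates. We refer to edges and requests together as \textit{items}.

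\subsection{Towers}

\begin{definition}[Tower]
A \textit{tower} for $(G,D)$ is a sequence of instances $(G_0,R_0)=(G,D),\dots,(G_L,R_L)$ with the following data for each $i<L$.
\begin{enumerate}
\item We have $R_{i+1}\subseteq R_i$. The requests of $R_i\setminus R_{i+1}$ are \textit{settled at level $i$}. They have a stored routing in $G_i$ of congestion $\bigO(1)$. Each of them uses $\bigO(\log n)$ paths of $\bigO(B)$ edges, and each edge lies on $\bigO(\log n)$ of the paths.
\item The vertices of $G_i$ are partitioned into clusters. Each cluster $X$ has a spanning subgraph $Y_X$ of $G_i[X]$. The graph $G_{i+1}$ arises by contracting each cluster and removing the edges of all $Y_X$. Other edges stay, even if they become loops. A \textit{port} at a vertex $v$ of $G_i$ is an end at $v$ of an item of $(G_{i+1},R_{i+1})$.
\item A cluster is either \textit{plain}, meaning a single vertex with no edges in $Y_X$, or it has weights $a$ and a router on $(Y_X,a)$. The weight $a(v)$ is at least $B$ times the number of ports at $v$. The router has cost $n^{\bigO(\delta)}$ and an integer congestion bound $c_X$ with $B\le c_X=\bigO(B)$.
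\end{enumerate}
\end{definition}

Plain clusters are not stored. All other data is kept in search trees, including the ports at each vertex and the stored paths through each edge.

\begin{lemma}\label{lem:lift}
In a tower of height $L=\bigO(1)$, we have $\dfc(G,D)\ge\dfc(G_L,R_L)$. Moreover, a stored routing of $R_L$ in $G_L$ of congestion $\bigO(1)$ yields a routing of $D$ in $G$ of congestion $\bigO(1)$, from which a walk $W$ can be sampled in expected time $n^{\bigO(\delta)}(1+\mathbb{E}|W|)$.
\end{lemma}

\begin{proof}
The top instance arises from $(G,D)$ by identifying vertices and dropping loops and requests. This gives the first claim.

Suppose $R_{i+1}$ is routed in $G_{i+1}$ with congestion $q\ge1$. Each visit of a walk to a vertex $X$ of $G_{i+1}$ joins two ports of the cluster $X$. If $X$ is not plain, replace the visit by a walk from its router. Each port is used by at most $q$ units, so the demand in $X$ respects $(q/B)a$ and causes congestion at most $qc_X/B=\bigO(q)$. Together with the settled requests, this routes $R_i$ in $G_i$ with congestion $\bigO(q)$. Repeat down to level $0$.

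To sample, pick a stored path of the request and expand it in this way. Each visit takes expected time $n^{\bigO(\delta)}$, and each level has at most $|W|+1$ visits.
\end{proof}

\subsection{Passing a Change through One Level}

A \textit{change} to an instance deletes some items, adds some \textit{fresh} vertices, and inserts some items. Its \textit{size} is the total number of these operations. Its \textit{impact} is the number of deletions, plus the number of ends of inserted items at vertices that are not fresh. Moving an end of an item to another vertex is expressed by deleting the item and inserting it again.

\begin{lemma}\label{lem:level}
Suppose $(G_i,R_i)$, with $i<L$, undergoes a change of size $f$ and impact $r$. With work $(f+r)\,n^{\bigO(\delta)}$, the data of level $i$ can be restored so that $(G_{i+1},R_{i+1})$ undergoes a change of size $f+\bigO(Br\log n)$ and impact $\bigO(r\log n)$. The congestion bound of a router grows by a factor of at most $7$, and a cost $\tau$ becomes $\tilde\bigO(\tau+B)$.
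\end{lemma}

\begin{proof}
We proceed in three steps.

\textit{Step 1.} Discard the stored paths of deleted requests. \textit{Release} every other request settled at level $i$ that has a stored path through a deleted edge, and discard its paths too. There are $\bigO(r\log n)$ released requests. Remove the deleted items from $(G_{i+1},R_{i+1})$ if they are present there. Add all inserted items and all released requests to $(G_{i+1},R_{i+1})$. Each fresh vertex becomes a plain cluster, and a fresh vertex of $G_{i+1}$. This creates $\bigO(r\log n)$ new ports in old clusters.

\textit{Step 2.} Consider a cluster $X$ with a router that lost an edge of $Y_X$ or gained a port. Let
\[
x(v)=c_X\cdot(\text{ends at $v$ of deleted edges of }Y_X)+B\cdot(\text{new ports at }v).
\]
What remains of the router is a scheme of defect $x$. Lemma~\ref{lem:prune} gives a set $P$ and a router on $Y_X-P$ for the weights $a+z$. The cluster $X\setminus P$ keeps the place of $X$ in $G_{i+1}$, and is left as an isolated vertex if it is empty.

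\textit{Step 3.} Each vertex of $P$ becomes a plain cluster, and a fresh vertex of $G_{i+1}$. The edges of $Y_X$ incident to $P$ are inserted into $G_{i+1}$. Every item of the next level with an end in $P$ has that end moved to the corresponding fresh vertex.

The ports gained by a vertex $v\in X\setminus P$ are those of Step 1 and its edges to $P$. As $c_X\ge B$, the weight $z(v)$ is at least $B$ times their number. So the tower conditions hold again.

Summed over the clusters, we have $|x|=\bigO(Br\log n)$ and hence $a(P)=\bigO(Br\log n)$. This bounds the number of vertices, edges and old ports at the sets $P$, which gives the bounds on size and work.

The impact on the next level has three sources. Step 1 contributes $\bigO(r\log n)$. The edges of $Y_X$ between $P$ and $X\setminus P$ number at most $|x|/c_X$. The old ports in $P$ number at most $a(P)/B$. Both of the latter sum to $\bigO(r\log n)$. The edges of $Y_X$ inside $P$ join fresh vertices and contribute nothing.
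\end{proof}

\subsection{Processing a Batch}\label{sec:batch}

Let $N$ denote the number of items of the top instance $(G_L,R_L)$. The following procedure adds levels until it can give a verdict. It also sets a \textit{margin} $g\ge0$.

\medskip
\noindent\textsc{Extend}:
\begin{enumerate}
\item While $N\ge B$, apply Lemma~\ref{lem:mwu} to $(G_L,R_L)$ with $\lambda=1$, $\beta=\lfloor N/B\rfloor$ and $h=4C_0B$. An empty $R_L$ counts as outcome (a), here and in step 2.
\begin{itemize}
\item In outcome (b$'$), set $g=\beta/(2C_0)$, give the verdict \no, and stop.
\item In outcome (a), settle the routed requests and let $R_{L+1}$ be the others. Let $a_0(v)$ be $\deg(v)$ plus $B$ times the number of ends of $R_{L+1}$ at $v$. Apply Lemma~\ref{lem:decomp} to the vertices with $a_0(v)>0$. Its clusters, with $Y_X=G_L[X]$, define a new level.
\end{itemize}
\item Once $N<B$, set $g=0$. Apply Lemma~\ref{lem:mwu} to eight copies of each request of $R_L$, with $\lambda=8$, $\beta=1$ and $h=B$. Give the verdict \yes{} in outcome (a), and \no{} in outcome (b).
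\end{enumerate}

\begin{lemma}\label{lem:extend}
\textsc{Extend} takes work $(N+1)\,n^{\bigO(\delta)}$ and adds at most $\lceil1/\delta\rceil$ levels. Afterwards $N=\bigO(B(1+g))$. A verdict \no{} implies $\dfc(G,D)>g$, and a verdict \yes{} comes with a routing of $R_L$ in $G_L$ of congestion $\bigO(1)$.
\end{lemma}

\begin{proof}
In step 1 we have $\beta\ge N/(2B)$, so $h$ is large enough for (b$'$). In that outcome, \eqref{eq:dual} gives $\dfc(G_L,R_L)>g$, and $N\le4C_0Bg$.

In outcome (a), the total weight is at most $2N+8\beta B\le10N$. Each port contributes $B$ to the weight of its cluster. So the next instance has at most $4(10N)^{1+\delta}/B\le N/n^\delta$ items. This bounds the number of levels and the work.

In step 2, the bound $h$ excludes no path. Outcome (b) and \eqref{eq:dual} then give $\dfc(G_L,R_L)>0$. In outcome (a), each request has at least four routed copies, and we average their flows. In both steps, Lemma~\ref{lem:lift} carries the deficiency bound over to $(G,D)$.
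\end{proof}

The structure starts with $L=0$, the verdict \yes{} and $g=0$. It processes a batch of $r\ge1$ updates by applying Lemma~\ref{lem:level} to the levels $0,\dots,L-1$ in order. Then, if $r\le g/\zeta$, it keeps its verdict and margin. Otherwise it calls \textsc{Extend}.

\begin{lemma}\label{lem:batch}
After each of at most $\zeta$ batches, the verdict has the guarantees of Theorem~\ref{thm:main}. A batch of $r$ updates takes work $r\,n^{\bigO(\delta)}$.
\end{lemma}

\begin{proof}
The height never exceeds $\zeta\lceil1/\delta\rceil$, and each router is pruned in at most $\zeta$ batches. So the bounds in the definition of a tower hold throughout. The factor lost per level in Lemma~\ref{lem:lift} is $7^\zeta\poly(\alpha,1/\delta)$, so the final congestion is $2^{\poly(1/\delta)}$.

A verdict of \textsc{Extend} is correct by Lemmas~\ref{lem:lift} and~\ref{lem:extend}. A verdict is kept only if $g>0$, in which case it is \no. The deficiency exceeded $g$ when the margin was set, and at most $\zeta\cdot g/\zeta$ updates have happened since. So the deficiency is still positive.

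By Lemma~\ref{lem:level}, the change that reaches level $i$ has impact $r\cdot\bigO(\log n)^i$ and size $Br\cdot\bigO(\log n)^i$. As the height is constant, passing the batch up takes work $r\,n^{\bigO(\delta)}$ and adds $\tilde\bigO(Br)$ items to the top instance.

Suppose \textsc{Extend} is called, so that $g<\zeta r$. After its previous call we had $N=\bigO(B(1+g))$, and at most $g+r$ updates have happened since. Hence $N=\tilde\bigO(Br)$, and the call takes work $r\,n^{\bigO(\delta)}$.
\end{proof}

\subsection{From Batches to Worst-Case Updates}\label{sec:worst}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start from the empty instance, and insert an initial instance item by item. Store the memory of the batch structure, and also the current instance, in binary tries with path copying. At a cost of $\bigO(\log n)$ per memory access, any earlier version can then be modified without being destroyed.

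Let $J=\zeta-1$ and $w_j=\lceil n^\delta\rceil^j$, so that $w_J\ge n$. Time counts updates. For $0\le j\le J$ and each multiple $t$ of $w_j$, we build a version $S_j(t)$ that represents the instance at time $t$. All versions for time $0$ are the empty structure.
\begin{itemize}
\item $S_J(t)$ arises from the empty structure by one batch that inserts the whole instance of time $t$.
\item For $j<J$, let $t'$ be the largest multiple of $w_{j+1}$ that is at most $\max(0,t-w_{j+1})$. Then $S_j(t)$ arises from $S_{j+1}(t')$ by one batch, consisting of the net effect of the fewer than $2w_{j+1}$ updates between $t'$ and $t$.
\end{itemize}
For $j\ge1$, the work for $S_j(t)$ is spread evenly over the next $w_j$ updates. Thus $S_{j+1}(t')$ is complete when it is needed. The version $S_0(t)$ is built at the end of update $t$, and supplies the verdict and the routing.

Every version has seen at most $J+1=\zeta$ batches. By Lemma~\ref{lem:batch}, each $j$ contributes $n^{\bigO(\delta)}$ work per update. This is $\bigO(n^\epsilon)$ by the choice of $\delta$. The memory allocated for $S_j(t)$ can be reused after $\bigO(w_j)$ updates, so the number of updates is not limited.
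\end{proof}

\subsection{Short Routes}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Here nothing is contracted. The initial oracle lengths $h+\mu$ in the proof of Lemma~\ref{lem:mwu} do not depend on $R$, $\lambda$ or $\beta$. So we can maintain these oracles for $G$ itself, and undo the length changes after each use. A call of the lemma on a set $R$ then takes work $|R|h\,n^{\bigO(\delta)}$, as the lengths in outcome (b) need not be written out.

Keep a set $R$ of \textit{open} requests, and stored paths for all others. A batch of $r$ updates changes the oracles, removes the deleted requests, and opens the inserted requests and those with a path through a deleted edge. If $r\le g/\zeta$, keep the verdict. Otherwise run \textsc{Extend} on $(G,R)$ with these modifications:
\begin{itemize}
\item use $N=|R|$ and the given $h$ in both steps,
\item use outcome (b) in place of (b$'$), and
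\item in outcome (a) of step 1, only store the paths and remove the routed requests from $R$.
\end{itemize}
By \eqref{eq:dual}, a verdict \no{} implies $\dfc^h(G,D)>g$. Each iteration of step 1 shrinks $R$ by a factor of at least $B/4$. Over $\zeta$ batches, the stored paths therefore come from $\bigO(1)$ calls of Lemma~\ref{lem:mwu}. So their congestion is constant, and a batch opens $\bigO(r\log n)$ requests. As in Lemma~\ref{lem:batch}, kept verdicts are correct, and $|R|=\tilde\bigO(Br)$ whenever \textsc{Extend} is called. A batch thus takes work $rh\,n^{\bigO(\delta)}$, and the reduction of Section~\ref{sec:worst} applies unchanged.
\end{proof}

\subsection{Estimating the Congestion}

\begin{proof}[Proof of Corollary~\ref{cor:value}]
The congestion is infinite exactly when adding the requests to $G$ as edges lowers the number of components. Two dynamic spanning forests with $n^{o(1)}$ worst-case update time \cite{CGLNPS20} detect this. Otherwise $\cng(G,D)\le n$.

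Let $\Lambda$ be an integer that is a large constant times $\log n$. For each power of two $\kappa$ with $1\le\kappa\le2n$, let $p=\min(1,\Lambda/\kappa)$. Let $D_\kappa$ contain each request independently with probability $p$. Run Theorem~\ref{thm:main}, with parameter $\epsilon/2$ and constant $C$, on $D_\kappa$ and $2p\kappa$ parallel copies of each edge.

If $\cng(G,D)\le\kappa$, restrict an optimal routing over simple paths to $D_\kappa$. By a Chernoff bound, it has congestion at most $2p\kappa$ in $G$ with high probability, so the verdict is \yes.

If $\cng(G,D)>4C\kappa$, duality gives lengths with $\ell(E)=1$ and $\sum_{i\in D}\dist_\ell(i)>4C\kappa$. Each term lies in $[0,1]$. So with high probability the sum over $D_\kappa$ exceeds $2Cp\kappa$, and the verdict is \no.

For $p=1$ both statements hold with certainty. The least $\kappa$ with verdict \yes{} therefore lies between $\max(1,\cng(G,D))/(4C)$ and $2\max(1,\cng(G,D))$.
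\end{proof}

\appendix

\section{Local Trimming}\label{app:flow}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
We maintain a set $P$, an integral flow of at most $u$ on each edge of $Y-P$, and integer heights. Initially $P$ is empty, and the flow and heights are zero. The \textit{mass} of $v\notin P$ is $s(v)+u|E(v,P)|$ plus its net inflow. Let $H=\lceil4u\ln|a|\rceil+2$.

While some vertex $v$ has mass above $a(v)$, do the following. If $v$ has an unsaturated edge to a vertex exactly one level lower, push one unit along it. Otherwise raise $v$ by one. These steps keep all masses nonnegative and preserve two invariants:
\begin{itemize}
\item an edge whose ends differ in height by at least two carries $u$ units downward, and
\item a vertex $v$ of positive height has mass at least $a(v)$.
\end{itemize}

When a vertex reaches height $H$, we make a cut. Let $S_j$ be the set of vertices outside $P$ of height at least $j$. Some $j$ with $1\le j<H$ satisfies $a(S_j\setminus S_{j+1})\le a(S_j)/(4u)$, since otherwise $a(S_H)<(1-\frac1{4u})^{H-1}|a|<1$. Move $S_j$ into $P$.

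Each edge from $S_j$ to a remaining vertex now supplies exactly $u$ units to that vertex. By the first invariant, this is a change only for edges between heights $j$ and $j-1$. There are at most $a(S_j)/(4u)$ of these, and each adds between $0$ and $2u$ units of mass. So the invariants still hold. The cut removes mass at least $a(S_j)$ and adds mass at most $a(S_j)/2$. Hence the total mass outside $P$ always satisfies
\[
u|\partial P|\ \le\ \text{total mass}\ \le\ |s|-a(P)/2 ,
\]
which gives both bounds on $P$. At termination every vertex has mass at most $a(v)$. Decomposing the flow and discarding its cycles gives the required paths.

The vertices that ever have positive height have total weight at most $3|s|$: at most $2|s|$ inside $P$, and at most $|s|$ outside it. So they are incident to $\bigO(|s|)$ edges. While such a vertex stays at one height, it pushes at most $2u$ times along each edge, and an edge that is unusable stays unusable. It therefore scans its edges once per height. There are at most $2|s|$ cuts, each located in time $\bigO(H)$ from the total weights of the heights. The total time is $\tilde\bigO(uH|s|)=\tilde\bigO(u^2|s|)$.
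\end{proof}

\end{document}
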